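\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\partial}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\begin{center}
{\bf\Large Poisson cohomology and finite determinacy\\[2mm] in any dimension}
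\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A plane Poisson germ with an isolated singularity has finite-dimensional cohomology and is determined by a finite jet. We extend this to every dimension. We first prove that formally equivalent analytic log symplectic germs are analytically equivalent, whatever the singularities of their degeneracy divisor. We then characterize the Poisson structures whose local cohomology is finite-dimensional in degrees at most two, and prove that all their germs are finitely determined. In particular, every holonomic Poisson germ is finitely determined.
\end{abstract}

\section{Introduction}

The second Poisson cohomology space, introduced in [L], consists of the first order deformations of a Poisson structure modulo changes of coordinates. For germs of functions, Tougeron's theorem [T] says that when the analogous space is finite-dimensional, the germ is determined by a finite jet. One would like to have such a theorem for Poisson structures.

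In the plane the situation is understood. Arnold [A] listed the simple germs, and Varchenko [V] classified powers of volume forms near an isolated singularity. Monnier [Mo] computed the cohomology of the germs $f(1+h)\p_x\wedge\p_y$ with $f$ quasihomogeneous of finite codimension. These normal forms rest on the finite determinacy of $f$ and on Moser's path method. Both tools are lost in higher dimension. The degeneracy divisor never has isolated singularities in dimension at least four [GP], and the segment between two Poisson structures does not in general consist of Poisson structures.

The known analytic normal forms in higher dimension concern particular models. Conn [Co] treated semisimple linear parts, and Dufour and Zung [DZ] treated $\mathfrak{aff}(n)$. Stolovitch [St] and Lohrmann [Lo] obtained normal forms under Diophantine conditions. The natural generalization of a plane germ with isolated singularity is a \emph{log symplectic} germ [Go], that is, a generically symplectic germ with reduced Pfaffian. For these, Pym [P] proved a Moser lemma with the divisor held fixed, and a normal form at elliptic points. Matviichuk, Pym and Schedler [MPS1] determined the normal forms and deformations when the divisor has normal crossings. Pym and Schedler [PS] introduced \emph{holonomic} Poisson structures, whose local cohomology is finite-dimensional. To our knowledge, no general convergence or determinacy theorem was known for either class.

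In this paper we prove the following results in every dimension, for real analytic and for holomorphic germs.
\begin{itemize}
\item A formal equivalence between log symplectic germs can be approximated to any order by analytic equivalences (Theorem \ref{conv}). There is no hypothesis on the singularities and no arithmetic condition.
\item The spaces $H^0$, $H^1$, $H^2$ of a holomorphic Poisson structure are finite-dimensional at every point if and only if it is log symplectic and satisfies an elementary condition in codimension two (Theorem \ref{crit}). We then say that it is of \emph{finite type}. Holonomic structures are of finite type.
\item Every germ of finite type is finitely determined (Theorem \ref{det}).
\end{itemize}
Thus finite-dimensional cohomology in degrees at most two, at all points near the origin, implies finite determinacy.

Section 2 fixes the notation. In Section 3 we prove the convergence theorem. Artin's theorem identifies the two divisors, and the main point is to find a convergent primitive for the difference of the two symplectic forms. This is in the spirit of the treatment of closed $1$-forms in [CM]. In Section 4 we study the cohomology through the $\cD$-modules of [PS]. The principle that codimension three is invisible in degree two comes from [PS], [MPS1] and [MPS2]. We apply it with coefficients in a module of sequences of power series, and this turns the existence of $b$-functions into the estimate needed for an iteration. We end with applications and with examples showing the role of the hypotheses.

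\section{Log symplectic germs}

Let $\K$ be $\R$ or $\C$. We write $\cO=\K\{x_1,\dots,x_n\}$, $\hO$ for its completion, and $\m$ for the maximal ideal of either ring. The order $\ord$ of a tensor is the least order of vanishing at $0$ of its coefficients. A real germ has a property defined for complex germs if its complexification has it.

For a Poisson germ $\Pi$, we denote by $H^j(\Pi)$ the cohomology of the germs of multivector fields with differential $\delta=[\,\cdot\,,\Pi]$. The Hamiltonian field of $h$ is $X_h=\Pi^\sharp dh$. The corank of $\Pi$ at a point is the dimension of the kernel of $\Pi^\sharp$. Two germs are \emph{equivalent} if $\varphi_*\Pi=\Pi'$ for a diffeomorphism $\varphi$ fixing $0$.

Let $n=2m$ and write $\Pi^m=f\,\p_1\wedge\dots\wedge\p_n$. We call $f$ the Pfaffian, and put $D=\{f=0\}$ and $\Sing D=\{f=df=0\}$. If $\varphi_*\Pi=\Pi'$, then $f'\circ\varphi=(\mathrm{Jac}\,\varphi)f$. Since Hamiltonian fields preserve $\Pi$, we have
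\begin{equation}\label{pf}
X_h(f)=(\dv X_h)\,f .
\end{equation}
The germ $\Pi$ is \emph{log symplectic} if $f$ is nonzero and has no multiple factor. We allow $f$ to be a unit.

For such an $f$, a meromorphic form $\alpha$ is \emph{logarithmic} [S] if $f\alpha$ and $f\,d\alpha$ are holomorphic. Near a smooth point of $D$ this means that $\alpha=\frac{df}{f}\wedge a+b$ with $a,b$ holomorphic. By Hartogs' theorem, we obtain:
\begin{equation}\label{wedge}
\text{if $\alpha_1,\dots,\alpha_r$ are logarithmic, then $f\,\alpha_1\wedge\dots\wedge\alpha_r$ is holomorphic.}
\end{equation}
The inverse $\omega$ of a log symplectic $\Pi$ is closed, and $f\omega$ is holomorphic by the cofactor formula for Pfaffians. So $\omega$ is logarithmic. Conversely, let $\omega$ be a closed logarithmic $2$-form such that $f\omega^m$ does not vanish. Then $f\omega^{m-1}$ is holomorphic by (\ref{wedge}), so $\omega$ is the inverse of a log symplectic structure.

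We call a point a \emph{double crossing} if $f$ is a unit times $y_1y_2$ in suitable coordinates at this point.

\begin{defi}\label{ft}
A holomorphic Poisson structure is of \emph{finite type} if it is log symplectic and if, outside an analytic subset of codimension at least three, every point has corank at most two or is a double crossing. A germ is of finite type if it has a representative of finite type.
\end{defi}

Points of corank at least four lie in $\Sing D$. So the condition only concerns the general points of the components of $\Sing D$ of codimension two. It holds automatically if $n=2$, if $D$ is normal, or if $D$ has normal crossings.

\section{Local models of log symplectic structures}

\begin{theo}\label{conv}
Let $\Pi$ and $\Pi'$ be analytic Poisson germs on $\K^n$, with $\Pi$ log symplectic. Suppose that $\hat\varphi_*\Pi=\Pi'$ for a formal diffeomorphism $\hat\varphi$. Then for every $k$ there is an analytic diffeomorphism $\varphi$ such that $\varphi_*\Pi=\Pi'$ and $\varphi\equiv\hat\varphi$ modulo $\m^k$.
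\end{theo}

We need two lemmas. The first is classical.

\begin{lem}\label{lines}
If a complex formal power series converges on every line whose direction lies in a nonempty open set, then it converges.
\end{lem}

\begin{proof}
Let $a_j$ be its homogeneous components. By Baire's theorem, there are a constant $C$ and a closed ball of centre $v$ and radius $r>0$ on which $|a_j|\le C^{j+1}$ for all $j$. Now $a_j(w)$ is the coefficient of $s^j$ in $a_j(v+sw)$. Cauchy's inequality gives $|a_j(w)|\le C^{j+1}$ for $|w|\le r$.
\end{proof}

\begin{lem}\label{prim}
Let $f\in\cO$ be nonzero and without multiple factors. Let $\hat\lambda$ be a $1$-form such that $f\hat\lambda$ has coefficients in $\hO$ and $f\,d\hat\lambda$ has coefficients in $\cO$. Then $\hat\lambda=\lambda_0+d\hat h$, where $f\lambda_0$ has coefficients in $\cO$ and $\hat h\in\hO$.
\end{lem}

\begin{proof}
The real case follows from the complex case by taking real parts. So let $\K=\C$, and put $\mu=f\hat\lambda=\sum\mu_jdx_j$ and $\eta=f\,d\hat\lambda$. We first show that
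\begin{equation}\label{res}
\mu_j\in\cO+f\hO\quad\text{for all }j.
\end{equation}
This is clear if $f$ is a unit. Otherwise we may assume that $f$ is a Weierstrass polynomial of degree $d$ in $x_1$. We write $x=(x_1,x')$ and $f_1=\p f/\p x_1$. The discriminant $\Delta(x')$ of $f$ is not zero, so $f_1$ is not a zero divisor in $\cO/(f)$.

Contracting the identity $df\wedge\mu=f(d\mu-\eta)$ with $\p_1$ gives
\begin{equation}\label{saito}
f_1\mu=\mu_1\,df+f\nu ,
\end{equation}
where $\nu$ has coefficients in $\hO$. With $G=\mu_1/f_1$, this reads $\hat\lambda=G\,df/f+\nu/f_1$. Hence $\eta=dG\wedge df+f\,d(\nu/f_1)$, and
\begin{equation}\label{dG}
i_{\p_1}\eta=(\p_1G)\,df-f_1\,dG+f\,i_{\p_1}d(\nu/f_1).
\end{equation}

Take $v\in\C^{n-1}$ at which the initial form of $\Delta$ does not vanish, and let $e=d!$. By Puiseux's theorem, $f(x_1,t^ev)$ has $d$ distinct roots $r_1,\dots,r_d\in t\,\C\{t\}$. The curves $\gamma_l(t)=(r_l(t),t^ev)$ satisfy $f\circ\gamma_l=0$ and $f_1\circ\gamma_l\neq0$. Pulling back (\ref{dG}), we get
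$$(f_1\circ\gamma_l)\,d(G\circ\gamma_l)=-\gamma_l^*\,i_{\p_1}\eta .$$
So the Laurent series $G\circ\gamma_l$ has a convergent derivative. It therefore converges, and so does $\mu_1\circ\gamma_l$.

By Weierstrass division, $\mu_1\equiv\sum_{i<d}a_i(x')x_1^i$ modulo $f\hO$, with formal coefficients $a_i$. We have just seen that the $d$ series $\sum_ia_i(t^ev)r_l(t)^i$ converge. The Vandermonde determinant of the $r_l$ is convergent and nonzero, so each $a_i(t^ev)$ converges. By Lemma \ref{lines} the $a_i$ converge, which proves (\ref{res}) for $j=1$.

By (\ref{saito}), the class of $f_1\mu_j$ in $\hO/(f)$ then lies in $\cO/(f)$. As $\hO/(f)$ is faithfully flat over $\cO/(f)$, this class is $f_1$ times an element of $\cO/(f)$, and $f_1$ is not a zero divisor in $\hO/(f)$. This proves (\ref{res}) for all $j$.

We can now write $\hat\lambda=\lambda_1+\sigma$, where $f\lambda_1$ converges and $\sigma$ has coefficients in $\hO$. Since $f^2d\sigma$ converges, so does $d\sigma$. By the analytic and the formal Poincar\'e lemmas, $\sigma=\sigma_0+d\hat h$ with $\sigma_0$ convergent. We take $\lambda_0=\lambda_1+\sigma_0$.
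\end{proof}

\begin{proof}[Proof of Theorem \ref{conv}]
Let $f$ and $f'$ be the Pfaffians. Put $e=(m-1)\ord f$ and $N=e+\max(k,2)$.

\smallskip\noindent{\bf 1. The divisors.}
The analytic equation $f'(y)=u\,f(x)$ has the formal solution $y=\hat\varphi(x)$, $u=\mathrm{Jac}\,\hat\varphi$. By Artin's theorem [Ar], it has a convergent solution $(\varphi_1,u)$ congruent to this one modulo $\m^N$. Then $\varphi_1$ is a diffeomorphism and $u$ is a unit. We replace $\Pi'$ by $(\varphi_1^{-1})_*\Pi'$, and $\hat\varphi$ by $\varphi_1^{-1}\circ\hat\varphi$. We may thus assume that $f'$ is a unit times $f$, and that $\hat\varphi\equiv\mathrm{id}$ modulo $\m^N$. The inverse forms $\omega$ and $\omega'$ are now logarithmic along the same divisor. Moreover $\hat\varphi^*\omega'=\omega$, and $\hat\varphi^*$ preserves the ideal $f\hO$.

\smallskip\noindent{\bf 2. A primitive of $\omega-\omega'$.}
The operator $Y=\log\hat\varphi^*$ is a formal vector field of order at least $N$, and it preserves $f\hO$. So $Y(f)=af$ with $\ord a\ge N-1$. The formula ${\cal L}_Y(\alpha/f)=({\cal L}_Y\alpha-a\alpha)/f$ shows that ${\cal L}_Y$ raises the order of the numerator by at least $N-1$. Since $\omega=\exp({\cal L}_Y)\,\omega'$ and $\omega'$ is closed, we get
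$$\omega-\omega'=d\hat\lambda,\qquad \hat\lambda=\sum_{j\ge1}\frac1{j!}\,i_Y{\cal L}_Y^{\,j-1}\omega',$$
with $\ord(f\hat\lambda)\ge N$ and $\ord\big(f(\omega-\omega')\big)\ge N-1$.

Write $\hat\lambda=\lambda_0+d\hat h$ as in Lemma \ref{prim}. Let $h$ be the Taylor polynomial of degree $N$ of $\hat h$, and put $\lambda=\lambda_0+dh$. Then $\lambda$ is a convergent logarithmic form, $d\lambda=\omega-\omega'$, and $\ord(f\lambda)\ge N$.

\smallskip\noindent{\bf 3. The path method.}
This step is the logarithmic Moser argument of [P], with control of the orders. Put $\omega_t=\omega'+t\,d\lambda$ and $\Omega=dx_1\wedge\dots\wedge dx_n$. By (\ref{wedge}), $f\omega_t^m=u_t\Omega$ with $u_t$ analytic. We have
$$f^{m-1}(u_t-u_0)\,\Omega=(f\omega_t)^m-(f\omega')^m ,$$
so $\ord(u_t-u_0)\ge N-1-e\ge1$. Hence $u_t(0)=u_0(0)\ne0$, and $\omega_t$ is log symplectic near $0$ for all $t\in[0,1]$.

Define $X_t$ by $i_{X_t}\omega_t=-\lambda$. Then
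$$u_t\,i_{X_t}\Omega=-m\,f\,\lambda\wedge\omega_t^{m-1},$$
so $X_t$ is analytic by (\ref{wedge}). Multiplying this identity by $f^{m-1}$ shows that $\ord X_t\ge N-e$. The flow $\rho_t$ of $X_t$ is therefore defined near $0$ for $t\in[0,1]$, and is congruent to the identity modulo $\m^k$. Finally,
$$\tfrac{d}{dt}\rho_t^*\omega_t=\rho_t^*(d\,i_{X_t}\omega_t+d\lambda)=0 .$$
So $\rho_1^*\omega=\omega'$, and $\varphi=\varphi_1\circ\rho_1^{-1}$ is the required equivalence between the original germs.
\end{proof}

We deduce a version of Arnold's theorem in all dimensions. Give positive integer weights $w_i$ to the coordinates, and grade tensors by the eigenvalues of the Lie derivative along $\sum w_ix_i\p_i$.

\begin{cor}\label{qh}
Let $\Pi_0$ be a quasihomogeneous log symplectic structure of degree $d$. Let $e\ge d$ be such that every quasihomogeneous $2$-cocycle of $\Pi_0$ of degree greater than $e$ is a coboundary. Consider analytic Poisson germs of the form $\Pi_0+(\text{terms of degree}>d)$. Two such germs which agree in all degrees at most $e$ are analytically equivalent.
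\end{cor}

\begin{proof}
Suppose that $\Pi$ and $\Pi'$ agree in degrees less than $k$, where $k>e$. The Jacobi identities in degree $k+d$ show that the part of degree $k$ of $\Pi'-\Pi$ is a cocycle of $\Pi_0$. So it equals $[X,\Pi_0]$, with $X$ of degree $k-d>0$. Then $\exp(-{\cal L}_X)\Pi'$ agrees with $\Pi$ up to degree $k$. By induction, $\Pi$ and $\Pi'$ are formally equivalent. The initial form of the Pfaffian of $\Pi$ has no multiple factor, so $\Pi$ is log symplectic and Theorem \ref{conv} applies.
\end{proof}

Such an $e$ exists whenever $H^2(\Pi_0)$ is finite-dimensional. In the plane, the basis of $H^2$ found in [Mo] allows $e=\max(d,2d)$.

\section{Poisson cohomology}

In Subsections 4.1 and 4.2 we take $\K=\C$.

\subsection{Cohomology with coefficients}

Let $\cD$ be the ring of germs at $0$ of holomorphic differential operators. In coordinates, the differentials $\delta$ are matrices with entries in $\cD$. For any left $\cD$-module $A$, the same matrices define a complex of multivectors with coefficients in $A$. We denote its cohomology by $H^j(\Pi,A)$, so that $H^j(\Pi,\cO)=H^j(\Pi)$. This complex is $\Hom_\cD(P_\bullet,A)$, where $P_\bullet$ is a finite complex of free left $\cD$-modules of finite rank, defined near $0$.

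The structure $\Pi$ is \emph{holonomic} on an open set if the homology sheaves of $P_\bullet$ are holonomic there. The definition in [PS] uses the dual complex. It is equivalent, since duality preserves holonomicity.

Let $\theta=\sum x_i\p_i$. For $k\in\Z$ put $V^k=\sum_\alpha\m^{k+|\alpha|}\p^\alpha\subset\cD$, where $\m^j=\cO$ for $j\le0$. An operator in $V^k$ raises the order of a series by at least $k$. Let $\cS$ be the set of operators $b(\theta)+R$, with $b$ a nonzero polynomial and $R\in V^1$. It is closed under products. We will use the following known results.

\begin{theo}\label{known}\
\begin{enumerate}
\item {\rm [K1]} If $\cM$ is a holonomic $\cD$-module, the spaces $\Ext^p_\cD(\cM,\cO)$ are finite-dimensional.
\item {\rm [K2]} If a coherent $\cD$-module $\cM$ is holonomic outside $\{g=0\}$, then $\cM[1/g]$ is holonomic.
\item {\rm [KK], [La]} Every element of a holonomic $\cD$-module is annihilated by an element of $\cS$.
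\item {\rm [PS], [MPS1]} A log symplectic structure is holonomic near every point of corank at most two, and near every double crossing.
\end{enumerate}
\end{theo}

Item 3 is the existence of a $b$-function along the submanifold $\{0\}$. It requires no regularity assumption. In item 4, the first case is the holonomicity of log symplectic surfaces, combined with the splitting theorem [W]. The second is the criterion of [MPS1] for normal crossings, which imposes no condition when there are only two branches.

\begin{lem}\label{depth}
Suppose that $\Pi$ is holonomic outside an analytic germ $Z$ of codimension at least three. Let $A$ be a left $\cD$-module which is flat over $\cO$. If $\Ext^p_\cD(\cM,A)$ is zero (resp.\ finite-dimensional) for all $p$ and all holonomic $\cM$, then $H^j(\Pi,A)$ is zero (resp.\ finite-dimensional) for $j\le2$.
\end{lem}

\begin{proof}
Let $I=(g_1,\dots,g_s)$ be the ideal of $Z$. Call a finitely generated $\cD$-module a torsion module if each of its elements is annihilated by a power of $I$. We claim that
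\begin{equation}\label{tors}
\Ext^p_\cD(\cN,A)=0\quad\text{for }p\le2\text{ and every torsion module }\cN .
\end{equation}
Let $N_0\subset\cN$ be a finitely generated $\cO$-submodule which generates $\cN$. We have an exact sequence $0\to\cN'\to\cD\otimes_\cO N_0\to\cN\to0$ of torsion modules. Since $\cD$ and $A$ are flat over $\cO$,
$$\Ext^p_\cD(\cD\otimes_\cO N_0,A)=\Ext^p_\cO(N_0,A)=\Ext^p_\cO(N_0,\cO)\otimes_\cO A .$$
This vanishes for $p\le2$, because $\cO$ is regular and the support of $N_0$ has codimension at least three. So $\Ext^p_\cD(\cN,A)$ is a quotient of $\Ext^{p-1}_\cD(\cN',A)$ for $p\le2$, and (\ref{tors}) follows by induction on $p$.

Let $H_q$ be a homology module of $P_\bullet$. By Theorem \ref{known}(2), the image $\cM_q$ of $H_q$ in $\bigoplus_iH_q[1/g_i]$ is holonomic. The kernel of $H_q\to\cM_q$ is a torsion module. By (\ref{tors}), $\Ext^p_\cD(H_q,A)$ is a quotient of $\Ext^p_\cD(\cM_q,A)$ for $p\le2$. We conclude with the spectral sequence $\Ext^p_\cD(H_q,A)\Rightarrow H^{p+q}(\Pi,A)$.
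\end{proof}

We now introduce the coefficients which will measure orders of vanishing. Among the sequences $(a_k)_{k\ge0}$ of elements of $\hO$, consider
$$\cB=\{(a_k):\ord a_k-k\text{ is bounded below}\},\qquad \cB_0=\{(a_k):\ord a_k-k\to+\infty\}.$$
Both are $\cD$-modules for the termwise action. We put $\cA=\cB/\cB_0$.

\begin{lem}\label{flat}
The module $\cA$ is flat over $\cO$.
\end{lem}

\begin{proof}
Let $\cO^r\xrightarrow{F}\cO^s\xrightarrow{G}\cO^t$ be exact. It suffices to show that this sequence stays exact over $\cA$. It is exact over $\hO$. By the Artin--Rees lemma, there is a constant $c$ such that every element of order at least $j$ in the image of $F$, or of $G$, has a formal preimage of order at least $j-c$.

Let $v\in\cB^s$ satisfy $Gv\in\cB_0^t$. Choosing such preimages term by term, we find $v'\in\cB_0^s$ with $Gv'=Gv$, and then $w\in\cB^r$ with $Fw=v-v'$.
\end{proof}

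\begin{lem}\label{van}
If $\cM$ is holonomic, then $\Ext^p_\cD(\cM,\cA)=0$ for all $p$.
\end{lem}

\begin{proof}
Let $Q=b(\theta)+R\in\cS$, and choose $j_0\ge0$ such that $b(j)\neq0$ for all integers $j\ge j_0$. The operator $Q$ acts on $\m^j/\m^{j+1}$ by the scalar $b(j)$. So it is a bijection of $\m^{j_0}\hO$ which preserves orders. Almost all terms of a sequence in $\cB$ lie in $\m^{j_0}\hO$, and changing finitely many terms does not affect its class in $\cA$. Hence $Q$ is bijective on $\cA$, that is,
\begin{equation}\label{cyc}
\Ext^p_\cD(\cD/\cD Q,\cA)=0\quad\text{for all }p.
\end{equation}

Let $\cal C$ be the class of finitely generated $\cD$-modules in which every element is annihilated by an element of $\cS$. It is closed under submodules and finite direct sums. By Theorem \ref{known}(3), it contains the holonomic modules. We recall the standard proof that it contains $\cD/\cD Q$.

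Let $u$ be the class of $1$, and $U^k=V^ku$. For $T\in V^k$ we have $b(\theta-k)T\equiv Tb(\theta)$ modulo $V^{k+1}$. Hence $b(\theta-k)U^k\subset U^{k+1}$. Given $v\in\cD/\cD Q$ and $N\in\Z$, it follows that $B(\theta)v\in U^N\cap\cD v$ for some nonzero polynomial $B$.

The Rees ring $\bigoplus_kV^kt^k$ is Noetherian. Indeed, its associated graded ring for the order of operators is the finitely generated commutative $\cO$-algebra $(\bigoplus_{j\in\Z}\m^jt^j)[\xi_1t^{-1},\dots,\xi_nt^{-1}]$. So the submodule $\bigoplus_k(U^k\cap\cD v)t^k$ of the cyclic module $\bigoplus_kU^kt^k$ is finitely generated. This gives a constant $c$ with $U^N\cap\cD v\subset V^{N-c}v$ for all $N$. Taking $N=c+1$, we get $B(\theta)v\in V^1v$, as required.

Consequently, every $\cM\in\cal C$ fits into an exact sequence
$$0\to\cM'\to\textstyle\bigoplus_{i=1}^r\cD/\cD Q_i\to\cM\to0$$
with $Q_i\in\cS$ and $\cM'\in\cal C$. By (\ref{cyc}), $\Hom_\cD(\cM,\cA)=0$ and $\Ext^p_\cD(\cM,\cA)\simeq\Ext^{p-1}_\cD(\cM',\cA)$. We conclude by induction on $p$.
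\end{proof}

\subsection{Finiteness of $H^0$, $H^1$ and $H^2$}

The next two lemmas describe what happens along a component of $\Sing D$ of codimension two.

\begin{lem}\label{node}
Let $\Pi$ be a log symplectic germ which vanishes along a submanifold $Z\ni0$ of codimension two, with $Z\subset\Sing D$. Suppose that $\dv X_h(0)\ne0$ for some $h$. Then the general point of $Z$ is a double crossing.
\end{lem}

\begin{proof}
The field $X_h$ vanishes along $Z$. Let $a,b$ be the eigenvalues of its linear part on the normal space at $0$, so that $a+b=\dv X_h(0)\neq0$. Let $E$ be the semisimple part of $X_h$ as a derivation of $\hO$. It preserves every ideal preserved by $X_h$, in particular the ideal of $Z$ and the ideal $(f)$. We can therefore choose formal coordinates $(y_1,y_2,z)$, and a generator $F$ of $f\hO$, such that
$$Z=\{y_1=y_2=0\},\qquad E=ay_1\p_{y_1}+by_2\p_{y_2},\qquad E(F)=(a+b)F .$$
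The last eigenvalue is given by (\ref{pf}). Thus $F=\sum c_{ij}(z)y_1^iy_2^j$, where the sum is over the pairs with
$$i+j\ge2,\qquad (i-1)a+(j-1)b=0 .$$
The series $F$ has no multiple factor, because the completion of a reduced analytic algebra is reduced. We claim that $c_{11}^2-4c_{20}c_{02}\ne0$.

Suppose first that $i,j\ge1$ in every term of $F$. If $ab\ne0$, then every term other than $c_{11}y_1y_2$ is divisible by $y_1^2y_2^2$. If $b=0$, every such term is divisible by $y_2^2$, and if $a=0$, by $y_1^2$. In each case $c_{11}\neq0$, which proves the claim.

Otherwise, by symmetry, there is a term with $j=0$. Then $b=ka$ for an integer $k\ge1$, and $a\ne0$. If $k=1$, then $F$ is a quadratic form in $y$ without multiple factor, so its discriminant is not zero. If $k\ge2$, then $F=y_1(c_{11}y_2+c_{k+1,0}\,y_1^k)$, and again $c_{11}\ne0$.

So the Hessian of $f$ has rank two at the general point of $Z$. The Morse lemma with parameters ends the proof.
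\end{proof}

\begin{lem}\label{inf}
Let $\Pi$ be a log symplectic germ which is the product of a symplectic germ and a germ $\Sigma$ of dimension at least four. Suppose that the Poisson structure of $\Sigma$ vanishes along a submanifold $Z'$ of codimension two, and that $\dv X_h$ vanishes on $Z'$ for every function $h$ on $\Sigma$. Then $H^2(\Pi)$ is infinite-dimensional.
\end{lem}

\begin{proof}
Choose coordinates $(y_1,y_2,z)$ on $\Sigma$ with $Z'=\{y_1=y_2=0\}$, and put $\cO_i=\cO[1/y_i]$. For $\phi\in\C\{z\}$ let $u=\phi/(y_1y_2)$. If $h$ is a function on $\Sigma$, then
$$X_h=\sum_{i,j}a_{ij}(z)\,y_j\p_{y_i}+O(|y|^2)\,\p_y+O(|y|)\,\p_z ,$$
where $a_{11}+a_{22}=\dv X_h|_{Z'}=0$. Hence $X_h(u)\equiv-(a_{11}+a_{22})u=0$ modulo $\cO_1+\cO_2$.

It follows that $X_u=Y_1-Y_2$, where $Y_i$ has coefficients in $\cO_i$. We choose $Y_i$ linearly in $\phi$. The bivector $\beta_\phi=\delta Y_1=\delta Y_2$ is a cocycle with coefficients in $\cO_1\cap\cO_2=\cO$. Since $\C\{z\}$ is infinite-dimensional, it suffices to show that the space $W$ of those $\phi$ for which $\beta_\phi$ is a coboundary is finite-dimensional.

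For $\phi\in W$ write $\beta_\phi=\delta Y$, with $Y$ holomorphic and linear in $\phi$. The fields $Y_i-Y$ preserve $\Pi$. So $Y_i-Y=\Pi^\sharp\alpha_i$ for closed meromorphic $1$-forms $\alpha_i$, and $\alpha_1-\alpha_2=du$. These two forms have the same residues along the finitely many components of $\{fy_1y_2=0\}$. We show that $\phi=0$ if these residues vanish, which will prove the lemma.

If they vanish, then $\alpha_i=dF_i$ on the complement of this hypersurface in a small polydisc. Outside $\{y_i=0\}$, the form $\alpha_i$ has at most simple poles along $D$, because $f\omega$ is holomorphic. A closed $1$-form with a simple pole and zero residue is holomorphic. So $F_i$ extends holomorphically to $\{y_i\ne0\}$. Now $u-F_1+F_2$ is constant. The coefficient of $(y_1y_2)^{-1}$ in its Laurent expansion is $\phi$, so $\phi=0$.
\end{proof}

\begin{theo}\label{crit}
For a holomorphic Poisson structure $\Pi$ on a connected complex manifold, the following conditions are equivalent.
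\begin{enumerate}
\item[(a)] At every point, the spaces $H^0$, $H^1$ and $H^2$ of the germ of $\Pi$ are finite-dimensional.
\item[(b)] $\Pi$ is of finite type.
\item[(c)] $\Pi$ is holonomic outside an analytic subset of codimension at least three.
\end{enumerate}
\end{theo}

\begin{proof}
Theorem \ref{known}(4) gives (b)$\Rightarrow$(c). Lemma \ref{depth} with $A=\cO$ and Theorem \ref{known}(1) give (c)$\Rightarrow$(a).

Assume (a). At a point of maximal rank, the germs of Casimir functions form an infinite-dimensional space unless $\Pi$ is symplectic there. So $f$ is not identically zero.

Let $Z$ be an irreducible component of $\Sing D$ of codimension one or two. It is preserved by the Hamiltonian flows. At a general point, $Z$ is smooth and the rank of $\Pi$ is constant along $Z$. The splitting theorem [W] writes the germ at this point as $S\times\Sigma$, with $S$ symplectic. Here $Z=S\times Z'$, and the Poisson structure of $\Sigma$ vanishes along $Z'$.

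\smallskip\noindent\emph{First case: $Z$ has codimension one.} Choose coordinates $(y,z)$ on $\Sigma$ such that $f$ is a unit times $y^k$, with $k\ge2$. There is at least one coordinate $z$, as $\dim\Sigma\ge2$. For $h$ a function on $\Sigma$, the field $X_h$ is divisible by $y$. So $\dv X_h=X_h(y)/y$ on $Z'$, while (\ref{pf}) gives $\dv X_h=k\,X_h(y)/y$ on $Z'$. Hence $X_h(y)$ is divisible by $y^2$ for all $h$, which means that $X_y$ is divisible by $y^2$. For every $\phi\in\C\{z\}$, the field
$$X_{\phi/y}=X_\phi/y-\phi X_y/y^2$$
is then a holomorphic cocycle. If it equals $X_g$ with $g$ holomorphic, then $\phi/y-g$ is constant, so $\phi=0$. Thus $H^1$ is infinite-dimensional, contrary to (a). This case does not occur, and $\Pi$ is log symplectic.

\smallskip\noindent\emph{Second case: $Z$ has codimension two.} If $\dim\Sigma=2$, then $\Pi$ has corank two outside a proper analytic subset of $Z$. If $\dim\Sigma\ge4$, then (a) and Lemma \ref{inf} show that some $\dv X_h$ is not identically zero on $Z'$. By Lemma \ref{node}, applied to $\Sigma$, the Hessian of $f$ has rank two somewhere on $Z$. So the points of $Z$ are double crossings outside a proper analytic subset.

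These proper subsets, together with the components of $\Sing D$ of codimension at least three, form the exceptional set required in Definition \ref{ft}.
\end{proof}

\subsection{Finite determinacy}

We return to $\K=\R$ or $\C$. The following lemma solves the cohomological equation approximately, with a loss of order which does not depend on $k$.

\begin{lem}\label{approx}
Let $\Pi$ be a germ of finite type. There is an integer $c\ge0$ with the following property. If $k\ge c$ and $\beta$ is a formal bivector with $\ord\beta\ge k$ and $\ord\delta\beta\ge2k-1$, then there is a formal vector field $X$ with
$$\ord X\ge k-c,\qquad \ord(\beta-\delta X)\ge k+1 .$$
\end{lem}

\begin{proof}
Taking real parts, we may assume that $\K=\C$. By Theorem \ref{crit} and Lemmas \ref{depth}, \ref{flat} and \ref{van}, we have $H^2(\Pi,\cA)=0$.

Suppose that no $c$ works. Then there are strictly increasing sequences $(c_i)$ and $(k_i)$, and bivectors $\beta_{k_i}$, such that the property fails for $c=c_i$, $k=k_i$ and $\beta=\beta_{k_i}$. Put $\beta_k=0$ for the other values of $k$. The sequence $(\beta_k)$ has coefficients in $\cB$, and $(\delta\beta_k)$ has coefficients in $\cB_0$. So $(\beta_k)$ defines a cocycle with coefficients in $\cA$, which must be a coboundary.

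This gives vector fields $X_k$ and a constant $c'$ such that $\ord X_k\ge k-c'$ and $\ord(\beta_k-\delta X_k)-k\to+\infty$. For large $i$ we have $c_i\ge c'$, and $X_{k_i}$ contradicts the choice of $\beta_{k_i}$.
\end{proof}

\begin{theo}\label{det}
Every analytic Poisson germ $\Pi$ of finite type is finitely determined. More precisely, there is an integer $c$ such that, for $k\ge2c+3$, every analytic Poisson germ $\Pi'$ with $\ord(\Pi'-\Pi)\ge k$ is of the form $\varphi_*\Pi$, where $\varphi$ is analytic and congruent to the identity modulo $\m^{k-c}$. If $\Pi'$ is only formal, the same holds with $\varphi$ formal.

In particular, every holonomic Poisson germ is finitely determined.
\end{theo}

\begin{proof}
Take $c$ as in Lemma \ref{approx}, and write $\Pi'=\Pi+\beta$. The Jacobi identity gives $2\delta\beta=-[\beta,\beta]$, so $\ord\delta\beta\ge2k-1$. Let $X$ be the vector field given by the lemma. Its order is at least two, and
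$$\exp(-{\cal L}_X)\Pi'=\Pi+(\beta-\delta X)-[X,\beta]+\sum_{j\ge2}\frac{(-1)^j}{j!}{\cal L}_X^{\,j}\,\Pi' .$$
We have $\ord[X,\beta]\ge2k-c-1$, and the last sum has order at least $2(k-c)-2$. Both bounds are at least $k+1$. So $\exp(-{\cal L}_X)\Pi'$ is a formal Poisson structure which differs from $\Pi$ by terms of order at least $k+1$.

We repeat the argument with $k+1$, $k+2$, and so on. The orders of the vector fields tend to infinity, so the compositions of their flows converge formally. The limit is a formal equivalence between $\Pi$ and $\Pi'$, congruent to the identity modulo $\m^{k-c}$. If $\Pi'$ is analytic, Theorem \ref{conv} replaces it by an analytic equivalence with the same property.
\end{proof}

\subsection{Examples}

\noindent\emph{Linear and quadratic parts.} Let $\mathfrak g$ be a Lie algebra whose linear Poisson structure has a nonzero Pfaffian without multiple factors. By Theorem \ref{conv}, an analytic Poisson germ with this linear part is analytically linearizable as soon as it is formally linearizable.

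Next let $\Pi_0=\sum_{i<j}\lambda_{ij}x_ix_j\p_i\wedge\p_j$, where the skew matrix $(\lambda_{ij})$ is invertible. The divisor has normal crossings, so $H^2(\Pi_0)$ is finite-dimensional. By Corollary \ref{qh}, the analytic Poisson germs with $2$-jet $\Pi_0$ are classified by jets of a fixed order. This holds whatever the arithmetic of the $\lambda_{ij}$.

\medskip\noindent\emph{Moduli spaces.} The Feigin--Odesskii structures $q_{2m+1,1}$ on $\mathbb P^{2m}$ are holonomic [PS], so they are finitely determined at every point.

Let $S$ be a Poisson surface whose zero divisor $C$ is reduced. Its Hilbert schemes of points carry Poisson structures [Bo], and these are not all holonomic if $C$ has a singularity other than a node [MPS2]. However, they are all of finite type. Indeed, the local structure at a subscheme is the product of those at its connected components. Outside codimension three, the part of the subscheme supported on $C$ is of one of the following kinds.
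\begin{itemize}
\item It is empty or a single point, and the corank is at most two.
\item It consists of two distinct smooth points of $C$, which gives a double crossing.
\item It is a double point transverse to $C$ at a smooth point. The Pfaffian is then a unit times the product of the two values of a local equation of $C$. This product is a local coordinate, so $D$ is smooth.
\end{itemize}
Hence these Hilbert schemes are finitely determined at every point.

\medskip\noindent\emph{A log symplectic structure which is not of finite type.} On $\C^4$ with coordinates $(x,y,s,z)$, put
$$\lambda=\frac1x\,d\log\Big(1-\frac xy\Big)+\frac zx\,d\log\Big(1-\frac{sx}y\Big),\qquad f=xy(y-x)(y-sx).$$
The form $\lambda$ is logarithmic along $\{f=0\}$. Near $x=0$, one sees this by using $x/y$ as a coordinate. The form $\omega=d\lambda$ satisfies $\omega^2=2\,dx\wedge dy\wedge dz\wedge ds/f$, so it is the inverse of a log symplectic structure $\Pi$.

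Under the scaling of $(x,y)$, the form $\omega$ has degree $-1$, so $\Pi$ has degree $1$. Hence $\Pi$ vanishes on the plane $x=y=0$, where $D$ has multiplicity four. By Lemmas \ref{node} and \ref{inf}, $H^2$ is infinite-dimensional at the points of this plane. Thus, unlike in dimension two, a reduced Pfaffian does not imply that $H^2$ is finite-dimensional.

\medskip\noindent\emph{Theorem \ref{conv} fails for non-reduced Pfaffians.} By [PY], there are a negative irrational number $\kappa$ and a germ $h(y_1,y_2)$ with $h(0)=0$ such that the foliation of
$$v_h=y_1\p_{y_1}+(\kappa+h)y_2\p_{y_2}$$
is not analytically linearizable. It is formally linearizable by a map preserving the axes.

On $\C^3$, consider the vector fields tangent to $\{xy_1y_2=0\}$ whose restriction to $\{x=0\}$ is a multiple of $v_h$. They form a Lie algebroid with basis $v_h$, $xy_2\p_{y_2}$, $x\p_x$. Its dual is a Poisson germ $\Pi_h$ on $\C^6$, with Pfaffian a constant multiple of $x^2y_1y_2$. The formal linearization makes $\Pi_h$ formally equivalent to the germ $\Pi_{h=0}$.

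An analytic equivalence would preserve the multiple component $\{x=0\}\simeq\C^5$. There the general rank is four, and the symplectic foliation is the pull-back of the foliation of $v_h$. Restricting to a plane transverse to $\{y_1=y_2=0\}$ and projecting, we would linearize this foliation analytically. So there is no analytic equivalence.

\medskip\noindent\emph{Theorem \ref{det} fails in the ${\cal C}^\infty$ category.} Arnold's normal forms in the plane also hold for smooth germs [Mo]. On $\R^4$, consider
$$\Pi=(x^2+y^2)\,\p_x\wedge(y\p_y+\p_z)+w\p_w\wedge\p_z .$$
Its Pfaffian is a constant multiple of $(x^2+y^2)yw$. Over $\C$, the general point of $\{x=y=0\}$ has corank two, and the other components of $\Sing D$ are generically double crossings. So $\Pi$ is of finite type.

Let $L=\{y=0,\ x\le0\}$ and $\tau=-\int_x^1ds/(s^2+y^2)$. Outside $L$, the functions $(\tau,y,w,z)$ are coordinates, in which $\Pi=\p_\tau\wedge(y\p_y+\p_z)+w\p_w\wedge\p_z$. In these coordinates, put
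$$\beta=e^{\tau+z}\p_y\wedge\p_w=g\,y\p_y\wedge w\p_w,\qquad g=e^{\tau+z}/(yw).$$
Then $[\beta,\beta]=0$. Also $[\Pi,\beta]=0$, because $X_g=\pm g(y\p_y-w\p_w)$.

If $\rho$ is the distance to $L$, then $\tau\le-1/(4\rho)$ near the origin, and each derivative of $\tau$ is bounded by a power of $1/\rho$. So $\beta$ extends to a smooth bivector which is flat along $L$. Thus $\Pi+\beta$ is a smooth Poisson germ with the same Taylor series as $\Pi$.

Its Pfaffian is a constant multiple of $(x^2+y^2)(yw+e^{\tau+z})$. The singular set of this function is the union of the plane $\{x=y=0\}$ and the half-plane $\{y=w=0,\ x\le0\}$. For $\Pi$ it is a union of two planes, so the two germs are not equivalent.

\begin{rem}
We do not know whether the log symplectic germs which are not of finite type are finitely determined. The cocycles of Lemma \ref{inf} may be obstructed. By Theorem \ref{conv}, this is now a purely formal question.
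\end{rem}

\begin{thebibliography}{MPS2}
\bibitem[A]{A} V. I. Arnold, Remarks on Poisson structures on a plane and on other powers of volume elements, J. Soviet Math. 47 (1989), 2509--2516.
\bibitem[Ar]{Ar} M. Artin, On the solutions of analytic equations, Invent. Math. 5 (1968), 277--291.
\bibitem[Bo]{Bo} F. Bottacin, Poisson structures on Hilbert schemes of points of a surface and integrable systems, Manuscripta Math. 97 (1998).
\bibitem[CM]{CM} D. Cerveau, J.-F. Mattei, Formes int\'egrables holomorphes singuli\`eres, Ast\'erisque 97 (1982).
\bibitem[Co]{Co} J. F. Conn, Normal forms for analytic Poisson structures, Ann. of Math. 119 (1984), 577--601.
\bibitem[DZ]{DZ} J.-P. Dufour, N. T. Zung, Nondegeneracy of the Lie algebra $\mathfrak{aff}(n)$, C. R. Math. Acad. Sci. Paris 335 (2002).
\bibitem[Go]{Go} R. Goto, Rozansky--Witten invariants of log symplectic manifolds, Contemp. Math. 309 (2002).
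\bibitem[GP]{GP} M. Gualtieri, B. Pym, Poisson modules and degeneracy loci, Proc. London Math. Soc. 107 (2013).
\bibitem[K1]{K1} M. Kashiwara, On the maximally overdetermined system of linear differential equations I, Publ. RIMS 10 (1975), 563--579.
\bibitem[K2]{K2} M. Kashiwara, On the holonomic systems of linear differential equations II, Invent. Math. 49 (1978), 121--135.
\bibitem[KK]{KK} M. Kashiwara, T. Kawai, Second-microlocalization and asymptotic expansions, Lecture Notes in Physics 126, Springer (1980).
\bibitem[La]{La} Y. Laurent, Polygone de Newton et $b$-fonctions pour les modules microdiff\'erentiels, Ann. Sci. \'Ecole Norm. Sup. 20 (1987).
\bibitem[L]{L} A. Lichnerowicz, Les vari\'et\'es de Poisson et leurs alg\`ebres de Lie associ\'ees, J. Differential Geom. 12 (1977), 253--300.
\bibitem[Lo]{Lo} P. Lohrmann, Normalisation holomorphe de structures de Poisson, Ergodic Theory Dynam. Systems 30 (2010).
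\bibitem[MPS1]{MPS1} M. Matviichuk, B. Pym, T. Schedler, A local Torelli theorem for log symplectic manifolds, arXiv:2010.08692.
\bibitem[MPS2]{MPS2} M. Matviichuk, B. Pym, T. Schedler, Holonomic Poisson geometry of Hilbert schemes, arXiv:2212.14763.
\bibitem[Mo]{Mo} P. Monnier, Poisson cohomology in dimension two, arXiv:math/0005261.
\bibitem[PY]{PY} R. P\'erez-Marco, J.-C. Yoccoz, Germes de feuilletages holomorphes \`a holonomie prescrite, Ast\'erisque 222 (1994).
\bibitem[P]{P} B. Pym, Elliptic singularities on log symplectic manifolds and Feigin--Odesskii Poisson brackets, arXiv:1507.05668.
\bibitem[PS]{PS} B. Pym, T. Schedler, Holonomic Poisson manifolds and deformations of elliptic algebras, arXiv:1707.06035.
\bibitem[S]{S} K. Saito, Theory of logarithmic differential forms and logarithmic vector fields, J. Fac. Sci. Univ. Tokyo 27 (1980), 265--291.
\bibitem[St]{St} L. Stolovitch, Sur les structures de Poisson singuli\`eres, arXiv:math/0402312.
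\bibitem[T]{T} J.-C. Tougeron, Id\'eaux de fonctions diff\'erentiables I, Ann. Inst. Fourier 18 (1968).
\bibitem[V]{V} A. N. Varchenko, Local classification of volume forms in the presence of a hypersurface, Funct. Anal. Appl. 19 (1985).
\bibitem[W]{W} A. Weinstein, The local structure of Poisson manifolds, J. Differential Geom. 18 (1983), 523--557.
\end{thebibliography}

\end{document}
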